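\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{cite}
\usepackage{microtype}
\usepackage[top=2.7cm,bottom=2.7cm,left=2.5cm,right=2.5cm]{geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\girth}{girth}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\title[Obstructions to short relations]{Obstructions to Short Relations in
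Iterated Wreath Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study relations among random elements of an iterated wreath product
and derive consequences for laws. First, we show that a reduced word of
length $\ell$, evaluated at random automorphisms of a rooted tree, moves
a vertex of depth $7\log_2\ell$ along a self-avoiding path with high
probability. This proves a conjecture of Gamburd, Hoory, Shahshahani,
Shalev and Vir\'ag. We deduce that a random Cayley graph of a Sylow
$2$-subgroup $G$ of a symmetric group of degree $2^n$ has girth at least
$(\log_2|G|)^{2/15}$, where the previous lower bound was of order
$\log\log|G|$. By patching local kernels of section homomorphisms, we
also lower the upper bound to $(\log_2|G|)^{1/2+o(1)}$.

Second, we prove that every law of an $n$-fold iterated wreath product of
a non-trivial transitive group has length at least $2^{3n/16}$. It follows
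that the first Grigorchuk group has polynomially bounded lawlessness growth.
\end{abstract}
\maketitle

\section{Introduction}

Iterated wreath products are the basic finite groups acting on rooted
trees. A transitive permutation group $P$ on an alphabet $A$, with
$|A|\geq2$, gives an $n$-fold wreath product $W_n(P)$ acting on the words
of length at most $n$. When $P=\Sym(A)$ this is the full automorphism
group of the truncated tree, and when $P=C_p$ it is a Sylow $p$-subgroup
of $\Sym(p^n)$. These groups also occur throughout the theory of
self-similar and branch groups; see \cite{BGS,Nek}. Every fixed relation
eventually fails in them: their inverse limit satisfies no law, and
independent random elements of it almost surely generate a free group
\cite{Abert,AV}.

The corresponding quantitative question asks how far down the tree one
must go before a word of length $\ell$ is seen to be non-trivial. The
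standard arguments spend about one level for each letter and give a depth
linear in $\ell$. For a power of a single generator, a logarithmic depth
is enough. The gap between these estimates is reflected in the girth of
random Cayley graphs, that is, in the length of a shortest relation among
a fixed number of independent uniform elements. Gamburd, Hoory,
Shahshahani, Shalev and Vir\'ag \cite{GHSSV} showed that for $G=W_n(C_2)$
the girth lies between a quantity of order $\log\log|G|$ and
$(\log|G|)^{\theta}$, for some $\theta<1$. Their upper bound comes from the
order of a random element, which was determined by Ab\'ert and Vir\'ag
\cite{AV} and corresponds to an exponent of about $0.77$.

To describe what was missing, the authors of \cite{GHSSV} interpreted the
successive sections of a word as the generations of a toy genetic model.
In the language of trees, the \emph{trajectory} of a vertex $v$ under a
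word $s_1\cdots s_\ell$ is the path
$v,\ v\cdot s_1,\ \ldots,\ v\cdot s_1\cdots s_\ell$ in the Schreier graph
of its level. An individual of the model is called free when the
corresponding trajectory crosses no edge twice. They conjectured a
positive answer to the first of the following questions, with the second
as its intended application.

\begin{prob}\label{prob:main}
Is there a constant $c$ such that, for every sufficiently long reduced
word $w$ in random automorphisms of the binary tree, with probability at
least $1/2$ some vertex of level $\lceil c\log|w|\rceil$ has a trajectory
crossing no edge twice? Is the girth of a random Cayley graph of
$W_n(C_2)$ at least a positive power of $\log|W_n(C_2)|$?
\end{prob}

Both answers are positive. For the first question we prove more: the
vertex can be prescribed, the trajectory does not even repeat a vertex,
and $P$ is arbitrary.

\begin{theoremA}
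Let $w$ be a reduced word of length $\ell\geq1$, evaluated at independent
uniform elements of $W_n(P)$, and let $v\in A^n$. Then
\begin{enumerate}[label=(\alph*)]
\item the trajectory of $v$ visits some vertex twice with probability at
most $\ell^5\,2^{-3n/4}$;
\item $w$ fixes $v$ with probability at most $\ell^4\,2^{-3n/4}$.
\end{enumerate}
\end{theoremA}

For $n\geq7\log_2\ell$, the probability in (a) is at most $\ell^{-1/4}$.
A logarithmic depth is necessary, because the level must contain $\ell+1$
vertices. In the proof we follow the sections of $w$ down a random branch.
A closed part of the trajectory that crosses some edge exactly once opens
at the next level with probability at least $1/2$. The difficulty comes
from the other closed parts, which may remain closed for many levels. A
counting argument shows that each of them is crowded with shorter ones. As
a consequence, a suitable sum of negative powers of the return times
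contracts in expectation at every level.

The second question of Problem~\ref{prob:main} concerns all words and all
vertices at once. We answer it and improve the upper bound as well.

\begin{theoremB}
Fix $P$ and a number of generators, at least two. With probability tending
to $1$ as $n\to\infty$, the random Cayley graph of $W_n(P)$ has girth
greater than $2^{2n/15}$. If $P=C_2$, then with probability tending to $1$
its girth is at most $2^{n/2+7\sqrt n}$.
\end{theoremB}

Since $\log_2|W_n(C_2)|=2^n-1$, the girth is $(\log|G|)^{\Theta(1)}$ for
these groups. We do not determine the exponent.

The second part of the paper is about \emph{laws}, the non-trivial words
that vanish under every substitution. The group $W_n(C_2)$ satisfies the
law $x^{2^n}$, and a conjecture attributed to Ab\'ert and Vir\'ag states
that it satisfies no shorter one. To our knowledge, the available lower
bounds are linear in $n$ \cite{Abert,GHSSV,Bradford}. Lower bounds for the
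ambient symmetric groups, such as the recent one in \cite{BMM}, give no
information about their subgroups.

\begin{theoremC}
Every law of $W_n(P)$ has length at least $2^{3n/16}$.
\end{theoremC}

Hence the length of the shortest law grows exponentially with $n$, for
every $P$. The conjectured exact value $2^n$ for $P=C_2$ remains open.

Bradford \cite{Bradford} introduced the lawlessness growth of a finitely
generated group, which measures the size of the elements needed to violate
a word of given length. He bounded it exponentially for the first
Grigorchuk group, using the iterated wreath products contained in that
group. Combined with Theorem~C, his approach gives the following.

\begin{theoremD}
Every infinite finitely generated regular branch torsion group has
polynomially bounded lawlessness growth. This applies to the first
Grigorchuk group and to the Gupta--Sidki groups.
\end{theoremD}

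Our strategy for the upper bound in Theorem~B comes from the work of
D'Angeli and Rodaro \cite{DR} on
freeness of self-similar groups. They lift section maps to a free group,
follow sections along random words, and show that a relation exists exactly
when there are local kernels at all the vertices of a level.
The lower bound in Theorem~B
excludes simultaneous local kernels, while the upper bound constructs them
and then applies the commutator patching of \cite[Sections~3 and~5]{DR}.
Some other ingredients are also known. The evolution of a word under random
lifts is the model of \cite{AV,GHSSV}. Balanced commutators are used to
construct laws in \cite{BM,KT}, and shrinking supports by commutators is a
classical device, used for instance in \cite{BBS}. The new ingredient is
the estimate on return times.

Notation and standard facts are collected in Section~\ref{sec:prelim}.
Section~\ref{sec:returns} contains the deterministic estimate on return
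times, from which Theorem~A is derived in Section~\ref{sec:random}. The two
halves of Theorem~B occupy Section~\ref{sec:girth}, and
Section~\ref{sec:laws} is devoted to Theorems~C and~D.

\section{Preliminaries}
\label{sec:prelim}

This section sets up iterated wreath products, describes the sections of a
word in terms of Schreier graphs, and states two inequalities from
probability theory.

\subsection{Actions on rooted trees}

Fix an alphabet $A$ of size $d\geq2$ and a transitive group
$P\leq\Sym(A)$. All actions are on the right, and $[g,h]=ghg^{-1}h^{-1}$.
The words of length at most $n$ form a rooted tree with levels
$A^0,\ldots,A^n$. An automorphism $g$ of this tree is described by its
\emph{labels} $\tau(g,u)\in\Sym(A)$, for $|u|<n$, where
\[
 (ua)\cdot g=(u\cdot g)\bigl(a\cdot\tau(g,u)\bigr)\qquad(a\in A).
\]
The group $W_n=W_n(P)$ consists of the automorphisms whose labels all lie
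in $P$. It is transitive on each level, and $W_{n+1}\simeq W_n\wr P$. If
$P$ has exponent $e$, then $g^{e^j}$ fixes $A^j$ pointwise for all
$g\in W_n$ and $j\leq n$.

For $u\in A^j$, the \emph{section} $g|_u\in W_{n-j}$ is defined by
$(uv)\cdot g=(u\cdot g)(v\cdot g|_u)$. One has
\begin{equation}\label{eq:sections}
 (gh)|_u=g|_u\,h|_{u\cdot g},\qquad
 g^{-1}|_u=\bigl(g|_{u\cdot g^{-1}}\bigr)^{-1}.
\end{equation}
A uniform element of $W_n$ has independent uniform labels. Therefore its
sections at the vertices of $A^j$ are independent and uniform in $W_{n-j}$,
and they are independent of its action on $A^j$.

\subsection{Free groups and Schreier graphs}

Let $F_X$ be the free group on a finite set $X$, and let
$\rho:F_X\to W_n$ be a homomorphism. We abbreviate $u\cdot\rho(w)$ to
$u\cdot w$, and we put
\[
 \girth(\rho):=\min\{|w|:1\neq w\in\ker(\rho)\}.
\]
By \eqref{eq:sections}, the map $\sigma_u(w):=\rho(w)|_u$ is a homomorphism
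on the stabilizer $\Stab(u)\leq F_X$. A non-trivial element of its kernel
is called a \emph{local kernel at $u$}.

The Schreier graph $\Gamma_j$ has vertex set $A^j$ and edge set
$A^j\times X$, the edge $(v,x)$ going from $v$ to $v\cdot x$. Let
$w=s_1\cdots s_\ell$ be a reduced word, let $u\in A^j$, and put
$v_i:=u\cdot s_1\cdots s_i$. In the trajectory $v_0,\ldots,v_\ell$ of $u$,
the $i$-th step crosses $e_i=(v_{i-1},x)$ forwards if $s_i=x$, and it
crosses $e_i=(v_i,x)$ backwards if $s_i=x^{-1}$. We set $\varepsilon_i=1$
in the first case and $\varepsilon_i=-1$ in the second. Since $w$ is
reduced, the trajectory is \emph{non-backtracking}: two consecutive steps
never cross one edge in opposite directions. Consequently the
\emph{lifted section}
\[
 \widehat\sigma_u(w):=e_1^{\varepsilon_1}\cdots e_\ell^{\varepsilon_\ell}
\]
is a reduced word of length $\ell$ in the free group on $A^j\times X$. By
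\eqref{eq:sections}, substituting $\rho(x)|_v$ for each edge $(v,x)$ turns
it into $\rho(w)|_u$.

We need two standard facts about free groups. First, a spanning tree of the
component $O$ of $u$ in $\Gamma_j$ yields a \emph{Schreier basis} of
$\Stab(u)$, indexed by the $1+(|X|-1)|O|$ edges of the component outside
the tree. The element indexed by $e$ has length less than $2|O|$; its
trajectory crosses $e$ once and otherwise stays in the tree. Second, the
centralizer of a non-trivial element of $F_X$ is a maximal cyclic subgroup
$C$. If $x\notin C$, then no non-trivial power of $x$ lies in $C$, and
$xCx^{-1}\cap C=1$.

\subsection{Random homomorphisms}

We call $\rho$ \emph{random} if the elements $\rho(x)$, $x\in X$, are
independent and uniform in $W_n$. The girth of the random Cayley graph is
then $\girth(\rho)$. The distribution of $\rho$ is invariant under
conjugation by $W_n$. Thus the probability that a trajectory has a given
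pattern of repeated vertices does not depend on its starting point in
$A^n$.

\begin{lemma}\label{lem:independent}
Let $\rho$ be random, condition on its action on $A^j$, and fix a Schreier
basis of $\Stab(u)$ for some $u\in A^j$. The images of the basis elements
under $\sigma_u$ are independent and uniform in $W_{n-j}$.
\end{lemma}

\begin{proof}
Condition also on the sections attached to the edges of the spanning tree.
The image of the basis element indexed by $e=(v,x)$ is then of the form
$g\,\rho(x)|_v\,h$, with $g$ and $h$ constant. The sections $\rho(x)|_v$
attached to the remaining edges are still independent and uniform.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $g$ be uniform in $W_n(C_2)$ and let $v\in A^n$. The cycle of $g$
through $v$ has length $2^B$, where $B$ is binomial with parameters $n$ and
$1/2$.
\end{lemma}

\begin{proof}
Consider the cycle through the prefix of $v$ of length $j<n$. On passing to
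the next prefix, its length doubles if the product of the labels along the
cycle is non-trivial, and is unchanged otherwise. Given the action on
$A^j$, this product is uniform in $C_2$.
\end{proof}

For such a binomial variable, Hoeffding's inequality \cite{Hoeffding} gives
$\PP(B\geq n/2+s)\leq\exp(-2s^2/n)$ for $s\geq0$. We also use Finner's
generalization of H\"older's inequality \cite{Finner}, in the following
form. Suppose that the events $E_1,\ldots,E_M$ are determined by subfamilies
of a finite family of independent random variables, and that each variable
belongs to at most $\ell$ of these subfamilies. Then
\begin{equation}\label{eq:finner}
 \PP(E_1\cap\cdots\cap E_M)\leq\prod_{i=1}^M\PP(E_i)^{1/\ell}.
\end{equation}

\section{Return times and locked loops}
\label{sec:returns}

No randomness is involved in this section. We fix a non-backtracking path
$\gamma$ of length $\ell$, with vertices $v_0,\ldots,v_\ell$, in a graph
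that may have multiple edges and edges with equal endpoints.

An interval $[a,b]$ with $0\leq a<b\leq\ell$ is a \emph{loop} of $\gamma$
if $v_a=v_b$. It is \emph{loose} if some edge is crossed exactly once, in
either direction, during the steps $a+1,\ldots,b$. Otherwise it is
\emph{locked}. The \emph{return time} of a position $i$ is
\[
 r(i):=\min\{r\geq1:i+r\leq\ell,\ v_{i+r}=v_i\},
\]
with $r(i)=\infty$ if there is no later visit to $v_i$. When $r(i)$ is
finite we write $i^+:=i+r(i)$, and we call $i$ loose or locked according to
the type of the loop $[i,i^+]$. The map $i\mapsto i^+$ is injective, since
$i$ is the last visit to $v_{i^+}$ before time $i^+$.

Fix a real number $\alpha>1$. With the convention $\infty^{-\alpha}=0$,
define
\[
 \Psi(\gamma):=\sum_{i=0}^{\ell}r(i)^{-\alpha}.
\]
We have $\Psi(\gamma)\leq\ell$, because $r(\ell)=\infty$. If $\gamma$
repeats a vertex, then $\Psi(\gamma)\geq\ell^{-\alpha}$.

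\subsection{Second returns}

When the first return of $i$ disappears in a lift of $\gamma$, the next
candidate comes after $r(i)+r(i^+)$ steps. This may be barely larger than
$r(i)$ for an individual position, but the sum over all positions behaves
as if every return time had doubled.

\begin{lemma}\label{lem:second}
We have
\[
 \sum_{i:\,r(i)<\infty}\bigl(r(i)+r(i^+)\bigr)^{-\alpha}
 \leq2^{-\alpha}\,\Psi(\gamma).
\]
\end{lemma}

\begin{proof}
By convexity of $x\mapsto x^{-\alpha}$, the term indexed by $i$ is at most
$2^{-\alpha-1}\bigl(r(i)^{-\alpha}+r(i^+)^{-\alpha}\bigr)$. This also holds
when $r(i^+)=\infty$. Now sum over $i$ and use the injectivity of
$i\mapsto i^+$.
\end{proof}

\subsection{The weight of locked loops}

A locked loop has few edges, hence few vertices, and so it must contain
many returns. For a loop $[a,b]$, put
\[
 T[a,b]:=\{t\geq a:\ r(t)<\infty,\ t^+\leq b-1\}.
\]

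\begin{lemma}\label{lem:crowding}
Let $[a,b]$ be a locked loop of length $L=b-a$. For every $\beta>0$,
\[
 \sum_{t\in T[a,b]}r(t)^{-\beta}\geq(L/2)^{1-\beta}.
\]
\end{lemma}

\begin{proof}
The edges crossed by the loop form a connected graph with at most $L/2$
edges. This graph is not a tree, because a non-backtracking path of
positive length in a tree is not closed. Hence its number $V$ of vertices
is at most its number of edges, and $V\leq L/2$.

Group the $L$ positions $a,\ldots,b-1$ according to the vertex they visit.
There are $V$ classes, and $T[a,b]$ consists of the positions that are not
last in their class. Thus $|T[a,b]|=L-V\geq L/2$. Within a class, the
return times of these positions add up to the difference between the last
and the first position. The $V$ last positions are distinct and at most
$b-1$, and the $V$ first positions are distinct and at least $a$. Therefore
\[
 \sum_{t\in T[a,b]}r(t)
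 \leq\sum_{m=0}^{V-1}\bigl((b-1-m)-(a+m)\bigr)=V(L-V).
\]
So the mean of $r$ over $T[a,b]$ is at most $V\leq L/2$. Since
$x\mapsto x^{-\beta}$ is convex and decreasing, Jensen's inequality bounds
the sum in the statement from below by
$|T[a,b]|\,(L/2)^{-\beta}\geq(L/2)^{1-\beta}$.
\end{proof}

We now charge each locked position to the returns inside its loop. The
resulting bound does not depend on how deeply the locked loops are nested.

\begin{prop}\label{prop:locked}
We have
\[
 \sum_{i\ \mathrm{locked}}r(i)^{-\alpha}\leq2^{1-\alpha}\,\Psi(\gamma).
\]
\end{prop}

\begin{proof}
Let $i$ be locked and put $T_i:=T[i,i^+]$. Lemma~\ref{lem:crowding}, with
$\beta=\alpha-1$, gives
\begin{equation}\label{eq:charge}
 r(i)^{-\alpha}
 =2^{2-\alpha}\,r(i)^{-2}\,\bigl(r(i)/2\bigr)^{2-\alpha}
 \leq2^{2-\alpha}\,r(i)^{-2}\sum_{t\in T_i}r(t)^{1-\alpha}.
\end{equation}
The position $i$ does not belong to $T_i$. Hence every $t\in T_i$ satisfies
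$i<t<t^+<i^+$.

Fix $t$ with $r(t)<\infty$, and let $I_t$ be the set of locked positions
$i$ such that $t\in T_i$. For $i\in I_t$, put $p_i:=t-i$ and
$q_i:=i^+-t^+$. These are positive integers with $r(i)=r(t)+p_i+q_i$. The
numbers $p_i$ are pairwise distinct, and so are the numbers $q_i$, by the
injectivity of $i\mapsto i^+$. By convexity,
\[
 r(i)^{-2}\leq\tfrac12\bigl(r(t)+2p_i\bigr)^{-2}
             +\tfrac12\bigl(r(t)+2q_i\bigr)^{-2}.
\]
It follows that
\[
 \sum_{i\in I_t}r(i)^{-2}
 \leq\sum_{m\geq1}\bigl(r(t)+2m\bigr)^{-2}
 \leq\int_0^\infty\frac{dx}{(r(t)+2x)^2}=\frac1{2r(t)}.
\]
Summing \eqref{eq:charge} over the locked positions and exchanging the two
sums, we obtain
\[
 \sum_{i\ \mathrm{locked}}r(i)^{-\alpha}
 \leq2^{2-\alpha}\sum_{t:\,r(t)<\infty}\frac{r(t)^{1-\alpha}}{2r(t)}
 =2^{1-\alpha}\,\Psi(\gamma).\qedhere
\]
\end{proof}

\section{Sections along a random branch}
\label{sec:random}

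We apply the preceding estimates to the trajectories of the successive
prefixes of a random vertex. Let $\rho:F_X\to W_n$ be random, let $w$ be a
reduced word of length $\ell\geq1$, and let $\xi_1\cdots\xi_n$ be uniform
in $A^n$ and independent of $\rho$. For $0\leq k\leq n$, denote by
$\gamma_k$ the trajectory of $\xi_1\cdots\xi_k$ under $w$. It is determined
by the $\sigma$-algebra $\mathcal F_k$ generated by $\xi_1,\ldots,\xi_k$
and the action of $\rho$ on $A^k$. Deleting last letters maps
$\gamma_{k+1}$ onto $\gamma_k$, so every loop of $\gamma_{k+1}$ is a loop
of $\gamma_k$.

\subsection{Contraction}

The first lemma explains the role of loose loops.

\begin{lemma}\label{lem:loose}
Let $k<n$. Conditionally on $\mathcal F_k$, a loose loop of $\gamma_k$ is a
loop of $\gamma_{k+1}$ with probability $1/d$.
\end{lemma}

\begin{proof}
For an edge $e=(v,x)$ of $\Gamma_k$, put $\tau_e:=\tau(\rho(x),v)$. Given
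$\mathcal F_k$, these labels are independent and uniform in $P$, and
$\xi_{k+1}$ is uniform and independent of them. Let $v_i$, $e_i$ and
$\varepsilon_i$ be the vertices, edges and signs of $\gamma_k$. The
vertices of $\gamma_{k+1}$ are the words $v_ic_i$, where
\[
 c_0=\xi_{k+1},\qquad c_i=c_{i-1}\cdot\tau_{e_i}^{\varepsilon_i}.
\]
Let $[a,b]$ be a loose loop of $\gamma_k$, and put
$h:=\tau_{e_{a+1}}^{\varepsilon_{a+1}}\cdots\tau_{e_b}^{\varepsilon_b}$.
Then $[a,b]$ is a loop of $\gamma_{k+1}$ if and only if $h$ fixes $c_a$.

Once all the labels are given, $c_a$ is the image of $\xi_{k+1}$ under a
fixed permutation. Hence $c_a$ is uniform in $A$ and independent of $h$.
Moreover $h$ is uniform in $P$, since some label occurs exactly once in the
product. As $P$ is transitive, $h$ fixes $c_a$ with probability $1/d$.
\end{proof}

Put
\begin{equation}\label{eq:lambda}
 \lambda=\lambda(\alpha):=\frac1d+3\Bigl(1-\frac1d\Bigr)2^{-\alpha}.
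\end{equation}

\begin{prop}\label{prop:contraction}
For $k<n$ we have
$\EE\bigl[\Psi(\gamma_{k+1})\mid\mathcal F_k\bigr]\leq\lambda\Psi(\gamma_k)$.
In particular, $\EE\,\Psi(\gamma_k)\leq\ell\lambda^k$ for every $k\leq n$.
\end{prop}

\begin{proof}
Let $r$ and $r'$ be the return times of $\gamma_k$ and $\gamma_{k+1}$. Then
$r'(i)\geq r(i)$ for all $i$, so only the positions with $r(i)<\infty$
contribute to $\Psi(\gamma_{k+1})$. For such a position, if $[i,i^+]$ is
not a loop of $\gamma_{k+1}$, then $r'(i)\geq r(i)+r(i^+)$. If $i$ is loose
in $\gamma_k$, Lemma~\ref{lem:loose} therefore gives
\[
 \EE\bigl[r'(i)^{-\alpha}\mid\mathcal F_k\bigr]
 \leq\frac1d\,r(i)^{-\alpha}
 +\Bigl(1-\frac1d\Bigr)\bigl(r(i)+r(i^+)\bigr)^{-\alpha}.
\]
If $i$ is locked, we use only
\[
 r'(i)^{-\alpha}\leq
 \frac1d\,r(i)^{-\alpha}+\Bigl(1-\frac1d\Bigr)r(i)^{-\alpha}.
\]
Add these inequalities, and apply Lemma~\ref{lem:second} to the loose
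positions and Proposition~\ref{prop:locked} to the locked ones. The result
is
\[
 \EE\bigl[\Psi(\gamma_{k+1})\mid\mathcal F_k\bigr]
 \leq\Bigl(\frac1d+\Bigl(1-\frac1d\Bigr)
 \bigl(2^{-\alpha}+2^{1-\alpha}\bigr)\Bigr)\Psi(\gamma_k)
 =\lambda\Psi(\gamma_k).
\]
The last assertion follows by induction from $\Psi(\gamma_0)\leq\ell$.
\end{proof}

\subsection{Self-avoidance and fixed points}

We can now prove Theorem~A, keeping $\alpha$ as a parameter.

\begin{theorem}\label{theo:avoid}
Let $\alpha>1$, let $\lambda$ be given by \eqref{eq:lambda}, and let
$v\in A^n$. Then:
\begin{enumerate}[label=(\roman*)]
\item the trajectory of $v$ under $w$ repeats a vertex with probability at
most $\ell^{\alpha+1}\lambda^n$;
\item $\PP(v\cdot w=v)\leq\ell^{\alpha}\lambda^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Neither probability depends on $v$, so we may take $v=\xi_1\cdots\xi_n$. If
$\gamma_n$ repeats a vertex, then $\Psi(\gamma_n)\geq\ell^{-\alpha}$. Thus
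(i) follows from Proposition~\ref{prop:contraction} and Markov's
inequality.

For (ii), let $p_k$ be the probability that $[0,\ell]$ is a loop of
$\gamma_k$, and let $q_k$ be the probability that it is a locked loop. In
the latter event, Lemma~\ref{lem:crowding} with $\beta=\alpha$ gives
$\Psi(\gamma_k)\geq(\ell/2)^{1-\alpha}$. By Markov's inequality,
\[
 q_k\leq(\ell/2)^{\alpha-1}\,\ell\lambda^k
 =2^{1-\alpha}\ell^\alpha\lambda^k.
\]
Lemma~\ref{lem:loose} shows that $p_{k+1}\leq(p_k-q_k)/d+q_k$. We have
$p_0=1\leq\ell^\alpha$. If $p_k\leq\ell^\alpha\lambda^k$, then
\[
 p_{k+1}\leq
 \Bigl(\frac1d+\Bigl(1-\frac1d\Bigr)2^{1-\alpha}\Bigr)\ell^\alpha\lambda^k
 \leq\ell^\alpha\lambda^{k+1},
\]
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Take $\alpha=4$ in Theorem~\ref{theo:avoid}. Since $d\geq2$,
\[
 \lambda(4)=\frac3{16}+\frac{13}{16d}\leq\frac{19}{32}<2^{-3/4},
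\]
where the last inequality is equivalent to $19^4=130321<131072=2^{17}$.
\end{proof}

Letting $\alpha$ vary with $n$ gives a bound on fixed points that is
uniform in the word.

\begin{cor}\label{cor:fixed}
Assume that $2\leq\ell\leq2^n$ and put $\kappa:=\log_2\ell$. The expected
number of vertices of $A^n$ fixed by $w$ is at most
\[
 \Bigl(\frac{3e(d-1)n}{\kappa}\Bigr)^{\kappa}.
\]
\end{cor}

\begin{proof}
By Theorem~\ref{theo:avoid}(ii), this expectation is at most
\[
 \ell^\alpha(d\lambda)^n
 =2^{\alpha\kappa}\bigl(1+3(d-1)2^{-\alpha}\bigr)^n
 \leq2^{\alpha\kappa}\exp\bigl(3(d-1)n2^{-\alpha}\bigr).
\]
Define $\alpha$ by $2^\alpha=3(d-1)n/\kappa$. Since $\kappa\leq n$, we have
$\alpha>1$, as required.
\end{proof}

\begin{rem}
For $P=C_2$ and an integer $\kappa$ with $1\leq\kappa\leq n$,
Lemma~\ref{lem:cycle} shows that the word $x^{2^\kappa}$ has on average
$\sum_{i\leq\kappa}\binom ni\geq(n/\kappa)^\kappa$ fixed points. In this
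case Corollary~\ref{cor:fixed} is therefore sharp up to a factor
$(3e)^\kappa$, which is polynomial in $\ell$ and independent of $n$.
\end{rem}

\section{Local kernels and girth}
\label{sec:girth}

A non-trivial word lies in $\ker(\rho)$ precisely when it is a local kernel
at every vertex of a given level. We first use this to rule out short
relations, and then to produce one. Throughout the section, $X$ is fixed
and $|X|\geq2$.

\subsection{Excluding short relations}

There are exponentially many words of length $\ell$, so the bound in
Theorem~A is too weak for a direct union bound. It can be amplified by
testing all the vertices of an intermediate level.

\begin{lemma}\label{lem:amplify}
Let $\rho$ be random, let $0\leq j\leq n$, and let $w$ be a non-trivial
reduced word of length at most $\ell$. Then
\[
 \PP\bigl(\rho(w)=1\bigr)
 \leq\bigl(\ell^4\,2^{-3(n-j)/4}\bigr)^{d^j/\ell}.
\]
\end{lemma}

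\begin{proof}
Condition on the action on $A^j$. This determines the lifted sections
$\widehat\sigma_u(w)$, for $u\in A^j$, and each of them is a reduced word of
length $|w|$. Their letters $(v,x)$ take the independent uniform values
$\rho(x)|_v\in W_{n-j}$. Let $E_u$ be the event that $\rho(w)|_u=1$.
Theorem~A(b), applied to $\widehat\sigma_u(w)$ and the group $W_{n-j}$,
bounds the conditional probability of $E_u$ by $\ell^4\,2^{-3(n-j)/4}$.

Every prefix of $w$ permutes $A^j$. Hence, for a fixed $i$, the
trajectories of distinct vertices cross distinct edges at their $i$-th
step. Each letter $(v,x)$ therefore occurs in at most $\ell$ of the words
$\widehat\sigma_u(w)$. If $\rho(w)=1$, then all the $d^j$ events $E_u$
occur, and the claim follows from \eqref{eq:finner}.
\end{proof}

\begin{theorem}\label{theo:lower}
Put $\ell:=\lfloor2^{2n/15}\rfloor$. For all sufficiently large $n$, a
random $\rho:F_X\to W_n(P)$ satisfies
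\[
 \PP\bigl(\girth(\rho)\leq\ell\bigr)\leq2^{-\ell}.
\]
\end{theorem}

\begin{proof}
Let $j$ be the least integer such that $2^j\geq\ell^2\log_2(6|X|)$. Then
$j\leq4n/15+O(1)$, and for large $n$
\[
 \ell^4\,2^{-3(n-j)/4}\leq2^{8n/15-11n/20+O(1)}=2^{-n/60+O(1)}\leq\tfrac12.
\]
By Lemma~\ref{lem:amplify}, each non-trivial reduced word of length at most
$\ell$ belongs to $\ker(\rho)$ with probability at most
$2^{-2^j/\ell}\leq(6|X|)^{-\ell}$. The number of these words is at most
$(2|X|+1)^\ell\leq(3|X|)^\ell$.
\end{proof}

\subsection{Patching local kernels}

For the rest of the section, let $P=C_2$. The next lemma is the
quantitative patching argument of \cite[Section~5]{DR}, adapted to
$2$-groups and stated without any transitivity assumption.

\begin{lemma}\label{lem:patch}
Let $\rho:F_X\to W_n(C_2)$ be any homomorphism and let $j\leq n$. If every
$u\in A^j$ has a local kernel of length at most $L$, then
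$\girth(\rho)\leq16^jL$.
\end{lemma}

\begin{proof}
Let $N\leq F_X$ be the pointwise stabilizer of $A^j$. It contains all
$2^j$-th powers, and every $\sigma_u$, with $u\in A^j$, is a homomorphism
on $N$. Say that a non-trivial $y\in N$ \emph{covers} a set
$S\subseteq A^j$ if $\sigma_u(y)=1$ for all $u\in S$. The $2^j$-th power of
a local kernel at $u$ covers $\{u\}$ and has length at most $2^jL$.

Suppose that $y$ covers $S$ and $y'$ covers $S'$, and that both have length
at most $M$, where $M\geq2^j$. If $y$ and $y'$ do not commute, put $c:=1$.
Otherwise they lie in the same maximal cyclic subgroup $C$, and we put
$c:=x^{2^j}$ for some $x\in X\setminus C$. Then $c\notin C$, so
$cyc^{-1}\notin C$. In both cases $c\in N$ and
\[
 y'':=[cyc^{-1},y']\neq1.
\]
For $u\in S\cup S'$, one of the two entries of this commutator has trivial
image under $\sigma_u$. Hence $y''$ covers $S\cup S'$, and
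$|y''|\leq4M+4\cdot2^j\leq8M$.

Start from the $2^j$ singletons and merge the sets in pairs. After $j$
rounds we obtain a word of length at most $8^j\,2^jL$ that covers $A^j$. It
fixes this level and all its sections there are trivial, so it is a
non-trivial element of $\ker(\rho)$.
\end{proof}

\subsection{Constructing local kernels}

By Lemma~\ref{lem:cycle}, most points of a random element of $W_m(C_2)$ lie
on cycles of length about $2^{m/2}$. A slightly larger power thus has small
support, although it is usually not trivial. Commutators of independent
elements remove what is left of the support, and the independent elements
are supplied by Schreier bases.

For $t\geq0$, define the balanced commutator $c_t$ in $2^t$ variables by
$c_0(g)=g$ and
\[
 c_{t+1}(g_1,\ldots,g_{2^{t+1}})
 :=\bigl[c_t(g_1,\ldots,g_{2^t}),\,c_t(g_{2^t+1},\ldots,g_{2^{t+1}})\bigr].
\]
It has length $4^t$.

\begin{lemma}\label{lem:shrink}
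Let $m\geq1$, $k:=\lceil m/2+\sqrt m\,\rceil$ and $R:=2^t$. If
$g_1,\ldots,g_R$ are independent and uniform in $W_m(C_2)$, then
\[
 \PP\bigl(c_t(g_1^{2^k},\ldots,g_R^{2^k})\neq1\bigr)\leq2^{m-R}.
\]
\end{lemma}

\begin{proof}
Write $\supp(g)$ for the set of vertices of $A^m$ moved by $g$. We first
recall why
\begin{equation}\label{eq:support}
 |\supp([g,h])|\leq3\,|\supp(g)\cap\supp(h)|.
\end{equation}
Put $\Delta:=\supp(g)\cap\supp(h)$, and suppose that none of $v$,
$v\cdot g$, $v\cdot h$ lies in $\Delta$. We claim that
$v\cdot gh=v\cdot hg$. By symmetry, we may assume that $g$ fixes $v$. If
$h$ also fixes $v$, the claim is clear. Otherwise $h$ moves $v\cdot h$, so
$g$ fixes $v\cdot h$, and both sides equal $v\cdot h$. This proves the
claim and hence \eqref{eq:support}.

Let $\delta_i$ be the probability that
$c_i(g_1^{2^k},\ldots,g_{2^i}^{2^k})$ moves a given vertex of $A^m$. It
does not depend on the vertex, by invariance under conjugation.
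Lemma~\ref{lem:cycle} and Hoeffding's inequality give $\delta_0\leq e^{-2}$.
The two entries of the outer commutator in $c_{i+1}$ are independent.
Taking expectations in \eqref{eq:support}, we get
$\delta_{i+1}\leq3\delta_i^2$. Thus
\[
 3\delta_t\leq(3\delta_0)^R\leq(3e^{-2})^R\leq2^{-R},
\]
and a union bound over the $2^m$ vertices finishes the proof.
\end{proof}

\begin{theorem}\label{theo:upper}
With probability tending to $1$ as $n\to\infty$, a random
$\rho:F_X\to W_n(C_2)$ satisfies $\girth(\rho)\leq2^{n/2+7\sqrt n}$.
\end{theorem}

\begin{proof}
Assume that $n$ is large, and put
\[
 j:=\lceil\sqrt n\,\rceil,\qquad m:=n-j,\qquad
 t:=\lceil\log_2(2n)\rceil,\qquad R:=2^t.
\]
Thus $2n\leq R<4n$. Let $k$ be as in Lemma~\ref{lem:shrink}.

We begin by showing that all the orbits of $F_X$ on $A^j$ are large. Fix
$u\in A^j$, and let $O_i$ be the orbit of its prefix $u_i$ of length $i$.
If $\Stab(u_i)$ exchanges the two children of $u_i$, then
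$|O_{i+1}|=2|O_i|$; otherwise $|O_{i+1}|=|O_i|$. A Schreier basis of
$\Stab(u_i)$ has at least two elements. By Lemma~\ref{lem:independent}, the
second alternative has probability at most $1/4$, conditionally on the
action on $A^i$. If $|O_j|<R$, then this alternative occurs for at least
$j-t$ values of $i$. The probability that some orbit on $A^j$ has fewer
than $R$ points is therefore at most
\[
 2^j\binom jt4^{-(j-t)}\leq(4j)^t\,2^{-j},
\]
which tends to $0$.

Now condition on an action on $A^j$ whose orbits all have at least $R$
points. For each $u\in A^j$, choose distinct elements $b_1,\ldots,b_R$ of a
Schreier basis of $\Stab(u)$, and put
\[
 z_u:=c_t\bigl(b_1^{2^k},\ldots,b_R^{2^k}\bigr)\in\Stab(u).
\]
Non-trivial elements of complementary free factors do not commute, so
induction on $t$ shows that $z_u\neq1$. Moreover
$|z_u|\leq R^2\,2^{k+j+1}$. The elements $\sigma_u(b_i)$ are independent
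and uniform in $W_m(C_2)$ by Lemma~\ref{lem:independent}. Since $\sigma_u$
is a homomorphism, Lemma~\ref{lem:shrink} shows that $z_u$ fails to be a
local kernel at $u$ with probability at most $2^{m-R}$. The probability
that this happens for some $u$ is at most $2^{n-R}\leq2^{-n}$.

Outside the two exceptional events, Lemma~\ref{lem:patch} gives
\[
 \girth(\rho)\leq R^2\,2^{k+5j+1}\leq2^{n/2+6\sqrt n+O(\log n)},
\]
which is at most $2^{n/2+7\sqrt n}$ for large $n$.
\end{proof}

Theorems~\ref{theo:lower} and~\ref{theo:upper} together prove Theorem~B.

\section{Laws and lawlessness growth}
\label{sec:laws}

We turn to statements in which no randomness appears. The group $P$ is
again arbitrary.

\subsection{Laws of iterated wreath products}

\begin{proof}[Proof of Theorem~C]
A law of length $\ell$ fixes every vertex with probability $1$. By
Theorem~A(b), this forces $\ell^4\,2^{-3n/4}\geq1$, that is,
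$\ell\geq2^{3n/16}$.
\end{proof}

If $P$ has exponent $e$, then $x^{e^n}$ is a law of $W_n(P)$. The shortest
law thus has length $2^{\Theta(n)}$ for each fixed $P$. Theorem~C can also
be read as a quantitative form of the fact that free groups are residually
$p$-finite.

\begin{cor}\label{cor:chain}
Let $p$ be a prime and let $w\in F_X$ have length $\ell\geq1$. There is a
chain $F_X=H_0\geq H_1\geq\cdots\geq H_n$ such that each $H_{i+1}$ is normal
of index $1$ or $p$ in $H_i$, and
\[
 w\notin H_n,\qquad n\leq\tfrac{16}3\log_2\ell+1.
\]
In particular, $w$ lies outside a subnormal subgroup whose index is a power
of $2$ not exceeding $2\ell^{16/3}$.
\end{cor}

\begin{proof}
Take $n:=\lfloor\frac{16}3\log_2\ell\rfloor+1$. By Theorem~C, there are
$\rho:F_X\to W_n(C_p)$ and $v\in A^n$ with $v\cdot w\neq v$. Let $H_i$ be
the stabilizer of the prefix of $v$ of length $i$. The group $H_i$ acts on
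the children of this prefix through $C_p$, and the kernel of this action is
$H_{i+1}$.
\end{proof}

\subsection{Application to branch groups}

Let $G$ be a finitely generated group satisfying no law, with a fixed word
length. Following \cite{Bradford}, its \emph{lawlessness growth} is
\[
 \mathcal A_G(\ell):=
 \max_{\substack{1\neq w\in F_{\{x,y\}}\\|w|\leq\ell}}\
 \min\{|g|+|h|:g,h\in G,\ w(g,h)\neq1\}.
\]
For a vertex $v$ of the infinite tree $A^*$ and $g\in\Aut(A^*)$, let
$\iota_v(g)$ be the automorphism that acts as $g$ on the subtree rooted at
$v$ and trivially elsewhere. A regular branch group $G\leq\Aut(A^*)$ has a
subgroup $K$ of finite index such that $\iota_v(K)\leq K$ for every $v$, and
this is the only part of the definition that we need. The first Grigorchuk
group and the Gupta--Sidki groups are infinite finitely generated regular
branch torsion groups; see \cite{BGS}.

\begin{theorem}\label{theo:branch}
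Let $G\leq\Aut(A^*)$ be finitely generated. Suppose that a subgroup $K$ of
finite index satisfies $\iota_v(K)\leq K$ for every vertex $v$ and contains
an element of prime order. Then $\mathcal A_G$ is bounded by a polynomial.
\end{theorem}

\begin{proof}
Let $s\in K$ have prime order $p$, and let $v$ be a vertex moved by $s$.
Define subgroups of $K$ by
\[
 H_0:=1,\qquad H_{n+1}:=\langle s,\iota_v(H_n)\rangle.
\]
The vertices $v,v\cdot s,\ldots,v\cdot s^{p-1}$ are distinct and lie on the
same level. The $p$ conjugates of $\iota_v(H_n)$ by the powers of $s$ are
supported on the subtrees rooted at these vertices. They therefore generate
their direct product, which fixes $v$, and $s$ permutes them cyclically.
Hence $H_{n+1}\simeq H_n\wr C_p$, and $H_n\simeq W_n(C_p)$.

The group $K$ is finitely generated. Choose a finite generating set
containing $s$, and let $D_n$ be the largest length of an element of $H_n$
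with respect to it. The homomorphism $\iota_v:K\to K$ multiplies lengths by
at most some constant $C\geq1$. Every element of $H_{n+1}$ can be written as
\[
 \iota_v(h_1)\,s\,\iota_v(h_2)\,s\cdots s\,\iota_v(h_p)\,s^i
 \qquad(h_1,\ldots,h_p\in H_n,\ 0\leq i<p).
\]
Thus $D_{n+1}\leq pCD_n+2p$, and $D_n\leq(3pC)^n$ by induction.

Let $w$ be a non-trivial word of length at most $\ell$, and put
$n:=\lfloor\frac{16}3\log_2\ell\rfloor+1$. By Theorem~C, there are
$g,h\in H_n$ with $w(g,h)\neq1$. Their lengths in $G$ are at most a constant
multiple of $(3pC)^n$, which is polynomial in $\ell$.
\end{proof}

If $G$ is an infinite torsion group, then $K$ contains an element of prime
order. Hence Theorem~\ref{theo:branch} implies Theorem~D.

The constants $3/16$ and $2/15$ come from a one-level estimate, and we do
not expect them to be optimal. Two questions describe what sharp results
might look like.

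\begin{prob}\label{prob:girth}
Is the girth of a random Cayley graph of $W_n(C_2)$ equal to
$2^{(1/2+o(1))n}$ with probability tending to $1$? Theorem~\ref{theo:upper}
gives the upper bound.
\end{prob}

\begin{prob}\label{prob:extremal}
Let $P=C_2$, and let $B$ be binomial with parameters $n$ and $1/2$. Does
every non-trivial reduced word $w$ satisfy
\[
 \PP(v\cdot w=v)\leq\PP\bigl(B\leq\log_2|w|\bigr)\qquad(v\in A^n)?
\]
Equality holds for the words $x^{2^k}$. A positive answer would show that
the shortest law of $W_n(C_2)$ has length exactly $2^n$.
\end{prob}

Our two bounds on the girth draw on opposite features of the cycles in a
random tree action. Return times grow geometrically from level to level,
and no arrangement of locked loops can stop this growth, so relations and
laws must be exponentially long. On the other hand, a typical cycle doubles
at only half of the levels, and patching turns this local information into
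a relation of length $2^{n/2+o(n)}$. Problems~\ref{prob:girth}
and~\ref{prob:extremal} ask whether the behaviour of a single cycle already
governs that of all words.

\end{document}
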